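\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Lim}{\mathcal{L}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\vol}{\mathrm{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title[Thin subgroups with two double cosets]{Thin subgroups with two double cosets in lattices of $\PSL(2,\R)^r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that for every $k$, every irreducible lattice in $\PSL(2,\R)^r$, $r\geq2$, acts $k$-transitively on the cosets of a finitely generated subgroup of infinite index. We also show that the lattice is the product of two finitely generated Fuchsian subgroups.
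\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

A subgroup of a lattice is called thin if it is Zariski dense and of infinite index. A basic problem in higher rank is to understand how much of a lattice a finitely generated thin subgroup can fill.

For an irreducible lattice $\Delta$ in $\PSL(2,\R)^r$, Geninska measured the size of a subgroup by its limit set. In \cite{Ge1} she determined the subgroups with the smallest limit sets, and in \cite{Ge2} she found thin subgroups whose Furstenberg limit set equals that of $\Delta$. In \cite{Ge3} she described the Furstenberg limit sets of all finitely generated nonelementary subgroups.

Here we show that thin subgroups can be big in a much stronger and purely algebraic sense. Every $\Delta$ is the union of two double cosets of a finitely generated thin subgroup. Two is the smallest number that a proper subgroup can have.

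The paper is laid out as follows. Section 2 collects the background. In Section 3 we extend subgroups that are Schottky groups in the first factor to subgroups that are lattices in the first factor. Section 4 contains the main idea, which is a reduction procedure for $k$-tuples of cosets. A coset is viewed as a slowly varying graph over $\bbH^2$ in $(\bbH^2)^r$. Harmonic functions and Ratner's theorem provide a path in $\bbH^2$ along which $k$ such graphs approach one another. This leaves only finitely many orbits of $k$-tuples.

In Section 5 we merge these orbits into one and obtain our main result (Theorem~\ref{T:Transitive} below). We write $p_j$ for the projection to the $j$-th factor.

\begin{thmA}
Let $\Delta$ be an irreducible lattice in $\PSL(2,\R)^r$ with $r\geq2$, and let $k\geq2$. There is a finitely generated subgroup $\Gamma$ of infinite index such that $\Delta$ acts faithfully and $k$-transitively on $\Delta/\Gamma$. In particular
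$$\Delta=\Gamma\cup\Gamma\delta\Gamma\qquad\text{for every }\delta\in\Delta\smallsetminus\Gamma.$$
The projection $p_1$ maps $\Gamma$ isomorphically onto a nonarithmetic lattice in $\PSL(2,\R)$, which is cocompact if $\Delta$ is.
\end{thmA}

The same method gives a factorization of $\Delta$ (see Theorem~\ref{T:Product}).

\begin{thmB}
Every irreducible lattice $\Delta$ in $\PSL(2,\R)^r$ with $r\geq2$ is a product $\Delta=\Gamma_1\Gamma_2$ of two subgroups, each of which is a closed surface group or a finitely generated free group. If $\Delta$ is cocompact, both can be taken to be closed surface groups.
\end{thmB}

The closest earlier results are the following. Margulis and Soifer \cite{MS} proved that $\Delta$ has maximal subgroups of infinite index. Gelander, Glasner and Soifer \cite{GGS} constructed highly transitive actions of center-free unbounded countable Zariski dense subgroups of $\mathrm{SL}_2$ over a local field. Both constructions involve infinitely many choices and do not provide finitely generated stabilizers. In Theorem~A the infinitely many conditions that express transitivity have to be met with finitely many generators. Finitely generated subgroups with finitely many double cosets were studied by Cornulier \cite{Co} in connection with wreath products. We know of no earlier example of infinite index in an irreducible lattice of higher rank. Theorem~B is an analogue for real Lie groups of the fact that the one-vertex lattices in products of two trees \cite{BM} are products of two free groups.

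At the end of Section 5 we describe the Furstenberg limit set of our groups and give some consequences of Theorem~A.

\section{Background}
Throughout, $r\geq2$ and $\Delta$ is an irreducible lattice in $G=\PSL(2,\R)^r$. We write $G=G_1\times G'$ with $G_1=\PSL(2,\R)$, and $g'$ for the projection of $g$ to $G'$. Similarly $X=\bbH^2\times X'$ with $X'=(\bbH^2)^{r-1}$, with base point $(o,o')$. Elements of $G$ act on $\bbH^2$ and on $\partial\bbH^2$ through $p_1$.

\subsection{Irreducible lattices in $\PSL(2,\R)^r$}\label{S:Lattices}
We use the following standard facts, see \cite{Ma} and \cite[Section 2.4]{Ge3}. Each $p_j$ is injective on $\Delta$, and the projections of $\Delta$ to $G_1$ and to $G'$ are dense. The group $\Delta$ is finitely presented, has finite abelianization and is arithmetic. On a subgroup of finite index, the traces of $p_j(\delta)$ are obtained, up to sign, from those of $p_1(\delta)$ by a field embedding. If $p_1(\delta)$ is hyperbolic, then every $p_j(\delta)$ is hyperbolic or elliptic of infinite order.

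If $\Delta$ is not cocompact, then up to an isometry of $X$ it is commensurable with a Hilbert modular group, and we have the following picture \cite[Chapter I]{Fr}. There are finitely many orbits of cusps $\kappa\in(\partial\bbH^2)^r$, and distinct cusps differ in every coordinate. To a cusp belongs a function
$$\beta_\kappa(x_1,\dots,x_r)=\sum_j\log\mathrm{Im}(h_jx_j),\qquad h_j\in\PSL(2,\R),\quad h_j\kappa_j=\infty.$$
These functions can be chosen $\Delta$-equivariantly and so that the horoballs $\{\beta_\kappa\geq0\}$ are disjoint and locally finite. The \textit{height} $\hgt=\max(0,\sup_\kappa\beta_\kappa)$ is a proper Lipschitz function on $\Delta\backslash X$, and it is $1$-Lipschitz in $x_1$. The stabilizer of $\kappa$ acts on the vectors $(\log\mathrm{Im}(h_jx_j))_{j\geq2}\in\R^{r-1}$ as a lattice of translations, and the kernel of this action is unipotent. If $\Delta$ is cocompact, there are no cusps and we set $\hgt=0$.

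\begin{lemma}\label{L:Elements}
Let $J^-,J^+\subset\partial\bbH^2$ and $U\subset G'$ be nonempty open sets. There is $\delta\in\Delta$ with $\delta'\in U$ and $\delta(\partial\bbH^2\smallsetminus J^-)\subset J^+$.
\end{lemma}
\begin{proof}
Choose $h\in G_1$ with $h(0)\in J^-$ and $h(\infty)\in J^+$, and choose $u\in U$. Let $a_t\in G_1$ be the map $z\mapsto e^tz$. By the Howe--Moore theorem and irreducibility, $a_t$ is mixing on $\Delta\backslash G$. Hence for all large $t$ there is $\delta=va_tw^{-1}\in\Delta$ with $v$ close to $(h,u)$ and $w$ close to $(h,1)$. This element has the required properties.
\end{proof}

\subsection{Schottky subgroups}
We call a subgroup $A$ of $\Delta$ \textit{Schottky} if $p_1(A)$ is a convex cocompact free group, possibly cyclic or trivial. Then $A$ acts freely and properly discontinuously on the dense open set $\Omega_A=\partial\bbH^2\smallsetminus\Lim_{p_1(A)}$. We need two forms of Klein's combination theorem.

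\begin{lemma}\label{L:Klein}
Let $A$ be Schottky.
\begin{itemize}
\item[(i)] Let $J_1^\pm,\dots,J_n^\pm$ be open arcs whose closures lie in $\Omega_A$ and embed disjointly in $A\backslash\Omega_A$. If $b_i\in\Delta$ maps the complement of $J_i^-$ into $J_i^+$, then $\langle A,b_1,\dots,b_n\rangle$ is Schottky and equals $A*\langle b_1\rangle*\dots*\langle b_n\rangle$.
\item[(ii)] If $B$ is Schottky, then $\langle A,\tau^{-1}B\tau\rangle$ is Schottky for some $\tau\in\Delta$.
\end{itemize}
\end{lemma}
In (i) one removes $2n$ half-planes from the funnels of $A\backslash\bbH^2$ and glues their boundaries in pairs. For (ii) one uses Lemma~\ref{L:Elements} to map the complement of a small arc of $\Omega_B$ into a small arc of $\Omega_A$.

\subsection{Cofinite subgroups}
We call a subgroup $\Gamma$ of $\Delta$ \textit{cofinite} if $p_1(\Gamma)$ is a lattice in $G_1$. These lattices are semi-arithmetic in the sense of \cite{SW}. A cofinite subgroup is finitely generated, and it has infinite index because $p_1(\Delta)$ is dense. Two subgroups are \textit{commensurable} if their intersection has finite index in both. By a theorem of Margulis \cite[Chapter IX]{Ma}, a nonarithmetic lattice in $G_1$ has finite index in its commensurator.

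\begin{lemma}\label{L:Ratner}
If $\Lambda_1,\dots,\Lambda_k$ are pairwise noncommensurable lattices in $G_1$, then $\{(h\lambda_1,\dots,h\lambda_k)\mid h\in G_1,\ \lambda_i\in\Lambda_i\}$ is dense in $G_1^k$.
\end{lemma}
\begin{proof}
By Ratner's theorem \cite{Ra}, the closure of the diagonal orbit of the base point in $\prod G_1/\Lambda_i$ is the orbit of a closed connected subgroup $L$ which contains the diagonal and meets $\prod\Lambda_i$ in a lattice. Such an $L$ is the product of the diagonals of the blocks of a partition of $\{1,\dots,k\}$. If $i\neq j$ were in one block, then $\Lambda_i\cap\Lambda_j$ would be a lattice. So $L=G_1^k$.
\end{proof}

\section{The extension of Schottky subgroups to cofinite subgroups}
This section leads to Proposition~\ref{P:Closing}, which places every Schottky subgroup inside a cofinite one. As in the work of Kahn and Markovic \cite{KM1,KM2}, we glue a surface from finitely many kinds of pieces and correct an imbalance by homology. We need no control of the geometry of the surface, so no estimates are required.

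A \textit{$\Delta$-surface} is a complete hyperbolic surface of finite area with compact geodesic boundary, possibly disconnected, together with an atlas whose coordinate changes lie in $p_1(\Delta)$.

We say that $\gamma\in\Delta$ is of \textit{Salem type} if $p_1(\gamma)$ is hyperbolic and the other components are elliptic. Then $\gamma'$ has a unique fixed point $z_\gamma\in X'$. The stabilizer of $z_\gamma$ in $\Delta$ is abelian, since $p_2$ embeds it in a circle group. The stabilizer of the oriented axis of $p_1(\gamma)$ is abelian too. So both are equal to the centralizer of $\gamma$. This group is discrete in $G_1$, hence infinite cyclic. Until the end of the proof of Lemma~\ref{L:Caps} we fix $\gamma$ of Salem type that generates its centralizer.

Let $H^+$ and $H^-$ be the closed half-planes bounded by the axis. A boundary component of a $\Delta$-surface has \textit{type} $(\gamma,\pm,n)$ if near it the surface is isomorphic to a collar of the boundary of $\langle\gamma^n\rangle\backslash\overline{\bbH^2\smallsetminus H^\pm}$. Components of types $(\gamma,+,n)$ and $(\gamma,-,n)$ can be glued to each other.

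\subsection{Sites, triangles and cycles}
A \textit{site} is one of the following objects.
\begin{itemize}
\item A half-plane $\delta H^\pm$ with $\delta\in\Delta$. Its \textit{shadow} is its closed arc at infinity. The \textit{position} of the half-plane and of its boundary axis is $\delta z_\gamma$. Distinct axes have distinct positions.
\item A pair $\delta(\kappa,E_\kappa)$ with $\delta\in\Delta$. Here $\kappa$ runs through representatives of the orbits of cusps, and $E_\kappa\subset X'$ is the preimage of a half-open fundamental parallelepiped for the lattice in $\R^{r-1}$ from Section~\ref{S:Lattices}. Its \textit{shadow} is the point $\delta\kappa_1$.
\end{itemize}
The stabilizer of a site of the second kind is unipotent. If $H^-\notin\Delta H^+$, we put $\sgn(\delta H^\pm)=\pm1$. In all other cases the sign of a site is $0$.

Sites are \textit{disjoint} if their shadows are. An \textit{edge} is an ordered pair of disjoint sites. The group $\Delta$ acts freely on the edges. A \textit{triangle} is a triple $(a,b,c)$ of disjoint sites in counterclockwise order. Its \textit{tile} is the right-angled hexagon bounded by $\partial a,\partial b,\partial c$ and their common perpendiculars, which we call \textit{seams}. For a site of the second kind the corresponding side degenerates to an ideal vertex. We write $\len(a,b,c)$ for the length of the side on $\partial a$, which is $0$ in the degenerate case.

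A \textit{cycle} is a real function $m$ on the triangles that is invariant under $\Delta$ and under cyclic permutations, is supported on finitely many $\Delta$-orbits, and satisfies
\begin{equation}\label{E:Balance}
\sum_c m(a,b,c)=\sum_c m(b,a,c)\qquad\text{for every edge }(a,b).
\end{equation}
Its \textit{imbalance} is $\sigma(m)=\sum m(a,b,c)\,\sgn(a)\,\len(a,b,c)$, where the sum is over the $\Delta$-orbits of triangles.

\begin{lemma}\label{L:Gluing}
The tiles of a nonzero cycle $m$ with nonnegative integer values can be glued to a $\Delta$-surface, compact if $\Delta$ is cocompact, whose boundary components have types $(\gamma,\pm,n)$. If $H^-\notin\Delta H^+$, the length of the boundary counted with these signs is $6\sigma(m)$.
\end{lemma}
\begin{proof}
For every orbit of triangles $(a,b,c)$ take $2m(a,b,c)$ copies of the tile. The number of seams in the orbit of an edge $(a,b)$ is $6\sum_cm(a,b,c)$. This is even and, by \eqref{E:Balance}, equal to the number for $(b,a)$. So we can pair each seam $(a,b)$ with another seam $(\delta b,\delta a)$ and glue them by $\delta$. The holonomy around a boundary component or an ideal vertex is a nontrivial element of the stabilizer of a site. Hence the boundary has the stated types, and the ideal vertices become cusps.
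\end{proof}

The line $\partial H^+\times\{z_\gamma\}$ is compact modulo $\gamma$, so its $\Delta$-translates are locally finite in $X$. Modulo $\gamma$, only finitely many other translates come within distance $2$ of it, and none of them has position $z_\gamma$. We can therefore fix $\varepsilon>0$ such that distinct axes whose positions are less than $2\varepsilon$ apart have distance at least $1$ in $\bbH^2$. A triangle is \textit{small} if it consists of half-planes whose positions are pairwise less than $\varepsilon$ apart.

The next proof averages decompositions of Epstein--Penner type \cite{EP} over the leaves $\bbH^2\times\{z\}$.

\begin{lemma}\label{L:Positive}
Every small triangle lies in the support of a nonnegative cycle of imbalance $0$.
\end{lemma}
\begin{proof}
\textbf{Step 1. The decomposition of a leaf.} Choose $C_0$ so large that the horoballs $\{\beta_\kappa\geq C_0\}$ have distance at least $1+\varepsilon$ from each other and from the translates of $\partial H^+\times\{z_\gamma\}$. Let $I\subset(0,\varepsilon)$ be a nonempty open set, to be chosen in Step~3. For $z\in X'$, call a half-plane site and its axis \textit{active} at $z$ if the distance from $z$ to its position lies in $I$. Call a site $(\kappa,E)$ \textit{active} if $z\in E$, and identify it in this case with the horodisc $\{x\mid\beta_\kappa(x,z)\geq C_0\}$. Every cusp has exactly one active site.

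The active axes and horodiscs have pairwise distance at least $1$. There is also $L$, independent of $z$, such that every point of $\bbH^2$ is within $L$ of one of them. Indeed, $\Delta z_\gamma$ is dense, so every $z$ has an active axis. This axis stays active near $z$, and $\Delta$ is cocompact on $\{\hgt\leq C_0\}$.

Let $W$ be a component of the complement of the active axes. Let $\mathcal S$ consist of the half-planes that border $W$ from outside and of the active horodiscs in $W$. For $a\in\mathcal S$ let $f_a$ be the $\sinh$ of the signed distance to $a$ if $a$ is a half-plane, and its exponential if $a$ is a horodisc. These functions are linear in the hyperboloid model. So the Voronoi cells
$$V_a=\{x\in\bbH^2\mid f_a(x)\leq f_b(x)\text{ for all }b\in\mathcal S\}$$
are convex. Each $V_a$ contains $a$ in its interior and lies in a neighborhood of $a$ of uniformly bounded radius. Hence the cells form a locally finite tiling of $\bbH^2$ by convex polygons with compact sides. The ideal boundary of $V_a$ is the shadow of $a$. Thus $\partial V_a$ is a single line, and the $1$-skeleton of the tiling is connected.

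By convexity, the cells around a vertex have the same cyclic order as their shadows. We call the corresponding cyclically ordered set of sites a \textit{face} at $z$. A side $V_a\cap V_b$ has two endpoints. Therefore, at a given $z$, an edge $(a,b)$ is a consecutive pair in at most one face, and it is so if and only if $(b,a)$ is.

\textbf{Step 2. The average.} For a finite set $\tau$ of sites let $\mu(\tau)$ be the volume of the set of $z\in X'$ at which $\tau$ is a face. This is finite, because two disjoint sites are both active only on a bounded set. The function $\mu$ is $\Delta$-invariant. It is supported on finitely many orbits, since a vertex $v$ of the tiling at $z$ satisfies $\hgt(v,z)\leq C_0$, and only finitely many sites can occur in the face of $v$ when $(v,z)$ stays in a compact set.

Replace each $\tau$ by the average of all its triangulations, with total weight $\mu(\tau)$. By Step~1 the result is a nonnegative cycle $m_0$. When $H^\pm$ is active, the feet of the perpendiculars to its Voronoi neighbors subdivide the whole line $\partial H^\pm$. So for almost every $y\in\partial H^\pm$, the triangles $(H^\pm,b,c)$ whose tile contains $y$ have total weight $\vol\{z\mid d(z,z_\gamma)\in I\}$. Integration over a period of $\gamma$ shows that the two signs contribute equally to $\sigma(m_0)$. Hence $\sigma(m_0)=0$.

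\textbf{Step 3. The given triangle.} Let $(a,b,c)$ be small. Choose $z$ close to the position of $a$ so that the distances from $z$ to the points of $\Delta z_\gamma$ are nonzero and all different. Only finitely many axes with position within $2\varepsilon$ of $z$ meet the tile of $(a,b,c)$. Let $I$ be a sufficiently small neighborhood of the distances from $z$ to the positions of $a,b,c$. Then at all points near $z$ the sites $a,b,c$ are active and no other active axis meets their tile. So they belong to one family $\mathcal S$. After moving $z$ slightly, off a null set, all faces at $z$ satisfy $\mu>0$.

Take a finite subtree of the $1$-skeleton that meets $V_a$, $V_b$ and $V_c$. The faces of its vertices fit together, along opposite edges, to one polygon of sites that contains $a,b,c$. Choose a triangulation of this polygon containing $(a,b,c)$, and subtract from it the averaged triangulations of these faces. Summing the $\Delta$-translates of the difference gives a cycle $m_1$. We have $\sigma(m_1)=0$, because all triangulations of a polygon cover the same segments on the axes. For small $t>0$ the cycle $m_0+tm_1$ is nonnegative, and it is positive at $(a,b,c)$.
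\end{proof}

\begin{lemma}\label{L:Imbalance}
If $H^-\notin\Delta H^+$, there is a cycle $m$ supported on small triangles with $\sigma(m)\neq0$.
\end{lemma}
\begin{proof}
Let $K$ be the flag complex on the vertex set $\Delta H^+$ in which two sites are adjacent if they are disjoint and their positions are less than $\varepsilon$ apart. By Lemma~\ref{L:Elements}, there is a vertex with shadow in any given open arc and position in any given open set. In particular $K$ is connected.

We claim that $K$ is simply connected. Let $(v_i)_{i\in\Z/n}$ be an edge loop. Choose pairwise disjoint vertices $w_i$ such that $w_i$ is disjoint from $v_i$ and $v_{i+1}$ and has almost the same position as $v_i$. The simplices $\{v_i,v_{i+1},w_i\}$ and $\{w_{i-1},w_i,v_i\}$ give a homotopy to the loop $(w_i)$. Now contract the positions of the $w_i$ to a point along geodesics of $X'$, in very small steps. Distances do not increase during the contraction. So we get a triangulated disc with boundary $(w_i)$ and a point of $X'$ for each interior vertex, such that adjacent points are less than $\varepsilon$ apart. Realize the interior vertices by sites with almost these positions that are disjoint from each other and from all $w_i$. This fills the loop in $K$.

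Suppose that $\sigma$ vanishes on all cycles supported on triangles of $K$. Then, on functions supported on these triangles, $\sigma$ factors through the linear map whose vanishing is \eqref{E:Balance}. This means that there is a $\Delta$-invariant antisymmetric function $\psi$ on the edges such that, for all triangles of $K$,
$$\psi(a,b)+\psi(b,c)+\psi(c,a)=\len(a,b,c)+\len(b,c,a)+\len(c,a,b).$$
Let $t_a$ be an arc length coordinate on $\partial a$ that increases in the counterclockwise direction of the shadow. Let $t_a(b)$ be its value at the foot of the perpendicular to $b$. Then $\len(a,b,c)=t_a(b)-t_a(c)$. So $t_a(b)-t_b(a)-\psi(a,b)$ is a $1$-cocycle on $K$, and therefore a coboundary. After changing the $t_a$ by constants we have $t_a(b)-t_b(a)=\psi(a,b)$ on all edges of $K$.

For $\delta\in\Delta$ the function $t_{\delta a}\circ\delta-t_a$ is a constant. Since $\psi$ is invariant and $K$ is connected, this constant $\chi(\delta)$ does not depend on $a$. So $\chi:\Delta\to\R$ is a homomorphism. But $|\chi(\gamma)|$ is the translation length of $p_1(\gamma)$, while $\Delta$ has finite abelianization. This is a contradiction.
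\end{proof}

\begin{lemma}\label{L:Caps}
For each sign $\pm$ and every sufficiently divisible $N$ there is a $\Delta$-surface with nonempty boundary, compact if $\Delta$ is cocompact, all of whose boundary components have type $(\gamma,\pm,N)$.
\end{lemma}
\begin{proof}
Assume first that $H^-\notin\Delta H^+$ and take $m$ from Lemma~\ref{L:Imbalance}. By Lemma~\ref{L:Positive} there is a cycle $m_0\geq|m|$ with $\sigma(m_0)=0$. One of the nonnegative cycles $m_0\pm m$ has imbalance of the required sign. The equations \eqref{E:Balance} have integer coefficients, so we can approximate this cycle by a rational one with the same support and clear denominators. Lemma~\ref{L:Gluing} now gives a connected $\Delta$-surface $Y$, with boundary types $(\gamma,\pm,n_j)$, whose signed boundary length has the required sign.

Let $N$ be a multiple of $4\prod n_j$. Fill in the $j$-th boundary component by a disc with a cone point of order $N/n_j\geq4$. The resulting orbifold has negative Euler characteristic, so it is finitely covered by a surface. Hence $Y$ has a finite cover with boundary types $(\gamma,\pm,N)$, in which the required sign occurs more often than the other one. Glue every component of the other sign to one of the required sign.

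If $H^-\in\Delta H^+$, the types $(\gamma,+,N)$ and $(\gamma,-,N)$ coincide. We then apply the same covering argument to any cycle from Lemma~\ref{L:Positive}.
\end{proof}

\subsection{Closing the funnels}
\begin{proposition}\label{P:Closing}
Every Schottky subgroup $A$ of $\Delta$ is contained in a torsion-free cofinite subgroup $\Gamma$ such that $p_1(\Gamma)$ is nonarithmetic, and cocompact if $\Delta$ is.
\end{proposition}
\begin{proof}
By Lemma~\ref{L:Klein} we may assume that $A$ is nonabelian. Let $c_1,\dots,c_n$ generate the stabilizers of components $I_1,\dots,I_n$ of $\Omega_A$ that represent the funnels.

If $u\in\PSL(2,\R)$ is hyperbolic or elliptic of infinite order, then the half-turn $b$ about a point of its axis, or about its fixed point, has the property that $b$, $ub$ and $u^{-1}b$ are elliptic. This is an open condition on $b$. Choose small disjoint arcs $J_i^\pm$ in a fundamental interval for $c_i$ in $I_i$. By Lemma~\ref{L:Elements} there are $b_i$ as in Lemma~\ref{L:Klein}(i) such that all components of $b_i'$ and $(c_i^{\pm1}b_i)'$ are elliptic.

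The convex core of $B=\langle A,b_1,\dots,b_n\rangle$ is that of $A$ with a pair of pants attached to each $c_i$. Its boundary components correspond to $b_i$ and to one of $c_i^{\pm1}b_i$. These elements are of Salem type, so the boundary components have types $(\gamma_j,\pm,d_j)$. Consider the homomorphism $B\to\Z/N$ that kills $A$ and maps every $b_i$ to $1$. It defines a cover $\Sigma$ of the core whose fundamental group contains $A$ and whose boundary types are $(\gamma_j,\pm,d_jN)$.

For sufficiently divisible $N$, Lemma~\ref{L:Caps} gives $\Delta$-surfaces $Y_j$ with $q_j\geq1$ boundary components, all of the opposite type $(\gamma_j,\mp,d_jN)$. Put $q=\prod q_j$ and glue $q$ copies of $\Sigma$ to $q/q_j$ copies of each $Y_j$. We get a $\Delta$-surface without boundary. The holonomy group of a component that contains a copy of $\Sigma$ is $p_1(\Gamma)$ for a torsion-free cofinite subgroup $\Gamma$ containing $A$ and $b_1^N$.

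Suppose that $p_1(\Gamma)$ is arithmetic. By Takeuchi \cite{Ta}, it has a subgroup of finite index whose traces are mapped into $[-2,2]$ by every nonidentity embedding of its trace field. The embedding given by $p_2$ is not the identity, because $b_1$ is of Salem type. So a subgroup of finite index of $p_2(\Gamma)$ has no hyperbolic elements. It is then elementary, hence solvable. This is impossible since $p_2$ is injective on $\Gamma$.
\end{proof}

\section{The reduction of tuples of cosets}
We fix $k\geq2$. The goal of this section is Corollary~\ref{C:Finite}, which reduces $k$-tuples of cosets to finitely many normal forms. We first solve a linear model problem on closed surfaces and then transplant the solution into $\Delta$. Keeping the configuration in a compact set during the iteration is in the spirit of the recurrent compact sets of Moreira and Yoccoz \cite{MY}.

\subsection{The linear model}
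We identify $T_{o'}X'$ in the usual way with a Euclidean subspace $\mathfrak p\cong\R^{2r-2}$ of the Lie algebra of $G'$. Choose closed surface groups $\Pi_1,\dots,\Pi_k\subset G_1$ of genus $r$ such that for $i\neq j$ no conjugate of $\Pi_i$ is commensurable with $\Pi_j$. This is possible because a commensurability class meets Teichm\"uller space in a countable set. These groups are unrelated to $\Delta$.

Integrating $2r-2$ linearly independent harmonic $1$-forms on $\Pi_i\backslash\bbH^2$, we obtain a harmonic map $f_i:\bbH^2\to\mathfrak p$ and a homomorphism $c_i:\Pi_i\to\mathfrak p$ with
$$f_i(wx)=f_i(x)+c_i(w)\qquad(w\in\Pi_i).$$

\begin{lemma}\label{L:Harmonic}
For all $\alpha,R_0>0$ there is $R_1$ with the following property. Let $h_1,\dots,h_k\in G_1$, let $\lambda\in\mathfrak p^k$ with $|\lambda|\geq1/2$, and put
$$\Phi(x)=\sum_i\langle\lambda_i,f_i(h_i^{-1}x)\rangle.$$
Then every sector of angle $\alpha$ with vertex $x\in\bbH^2$ contains a point $y$ with $R_0<d(x,y)<R_1$ and $\Phi(y)>\Phi(x)+1$.
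\end{lemma}
\begin{proof}
We may assume that $x=o$ and $|\lambda|=1/2$. The function $\Phi-\Phi(o)$ depends continuously on $\lambda$ and on the point $(h_i\Pi_i)$ of the compact space $Z=\prod G_1/\Pi_i$. Every open sector contains half-planes far from its vertex. By compactness it is therefore enough to show that $\Phi$ is unbounded above on every half-plane.

Suppose that $\Phi$ is bounded above on a half-plane. By Fatou's theorem it has a finite nontangential limit at an interior point $\xi$ of the ideal arc of this half-plane. Choose $u_n\in G_1$ such that $u_no$ tends to $\xi$ along a geodesic. Then $\Phi\circ u_n$ converges to a constant on compact sets. So at a limit point of $(u_n^{-1}h_i\Pi_i)$ in $Z$, the corresponding function is constant.

For our fixed $\lambda$, the set of points of $Z$ with this property is thus nonempty. It is also closed and $G_1$-invariant. By Lemma~\ref{L:Ratner} all $G_1$-orbits in $Z$ are dense, so this set is $Z$. Varying only $h_i$, we see that the differential of $\langle\lambda_i,f_i\rangle$ is a $G_1$-invariant $1$-form on $\bbH^2$, hence zero. By linear independence $\lambda_i=0$ for all $i$, a contradiction.
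\end{proof}

\subsection{The transfer to the lattice}
The following lemma is a truncated form of Bowen's perturbation theorem \cite{Bo}, and we follow his proof.

\begin{lemma}\label{L:Bowen}
Let $F$ be free with finite basis $S$ and let $\rho:F\to G$ be a homomorphism. Let $M\subset\Delta\backslash G$ be compact, let $\Delta g_0\in M$, and let $U$ be a neighborhood of $1$ in $G$. There is a finite connected graph $Y$ with base vertex $v_0$, and there are elements $P(v)\in G$ for its vertices, with $P(v_0)\in g_0U$, such that:
\begin{itemize}
\item[(i)] Each oriented edge $e$ from $v$ to $w$ carries a label $s\in S^{\pm1}$ and an element $\delta_e\in\Delta$ with $\delta_eP(w)\in P(v)\rho(s)U$. The reversed edge carries $s^{-1}$ and $\delta_e^{-1}$.
\item[(ii)] At most one edge with a given label leaves a vertex $v$, and exactly one does if $\Delta P(v)\in M$.
\end{itemize}
\end{lemma}
\begin{proof}
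Take a compact set containing a neighborhood of $M$ and the translates of this neighborhood by all $\rho(s)^{\pm1}$. Partition it into very small Borel sets $Z_1,\dots,Z_n$, and let $Z_0$ be its complement. The numbers $n_j=\vol(Z_j)$ and $n^s_{jl}=\vol(Z_j\rho(s)\cap Z_l)$ satisfy
$$\sum_ln^s_{jl}=n_j=\sum_ln^s_{lj}\qquad(s\in S).$$
These equations have a solution in nonnegative integers with the same zeros, which we denote by the same letters. Take $n_j$ vertices $v$ with $\Delta P(v)\in Z_j$. Draw $n^s_{jl}$ edges with label $s$ from the vertices over $Z_j$ to those over $Z_l$, in such a way that each vertex has one incoming and one outgoing $s$-edge. Delete the vertices over $Z_0$, and keep the component of a vertex $v_0$ that lies over a point close to $\Delta g_0$.
\end{proof}

\begin{proposition}\label{P:Reduction}
There are Schottky subgroups $A_1,\dots,A_k$ of $\Delta$, a neighborhood $O$ of $1$ in $G_1$ and a finite set $\mathcal T_0\subset\Delta^k$ with the following property. If $\delta_1,\dots,\delta_k\in\Delta$ satisfy $p_1(\delta_1^{-1}\delta_i)\in O$ for all $i$, then there are $\delta\in\Delta$ and $t\in\mathcal T_0$ with $\delta_iA_i=\delta t_iA_i$ for all $i$.
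\end{proposition}
Note that nothing is assumed about the components $\delta_i'$.
\begin{proof}
\textbf{Step 1. The constants.} Put $\alpha=\pi/(4k)$. There is $C>0$ such that $d(y,q)\geq d(x,y)+d(x,q)-C$ whenever the angle at $x\in\bbH^2$ between $y$ and $q$ is at least $\alpha/2$. Let $D>0$ be such that a half-plane at distance at least $D$ is seen under an angle at most $\alpha$. For $d(x,y)\geq R_0:=C+1$ we obtain:
\begin{itemize}
\item[(a)] If $H$ is a half-plane with $d(x,H)\geq D$, and $[x,y]$ makes an angle at least $\alpha$ with the shortest segment from $x$ to $H$, then $d(y,H)\geq d(x,H)+1$.
\item[(b)] If $[x,y]$ makes an angle at least $\alpha$ with the ray from $x$ to $\kappa_1$, then $\beta_\kappa(y,z)\leq\beta_\kappa(x,z)-1$ for all $z\in X'$.
\end{itemize}
Take $R_1$ from Lemma~\ref{L:Harmonic} and put $T=\hgt(o,o')+2R_1+3$.

By subgroup separability \cite{Sc}, $\Pi_i\backslash\bbH^2$ has finite covers containing simple closed geodesics with arbitrarily wide embedded collars. Cutting along such a geodesic, we find a convex cocompact free subgroup $F_i\subset\Pi_i$ such that the boundary geodesics of the convex hull $\mathcal C_i$ of its limit set are more than $2(D+R_1+1)$ apart. The \textit{depth} of a point is its distance to the complement of $\mathcal C_i$. Fix a basis of $F_i$, a compact set $Q_i$ with $F_iQ_i=\mathcal C_i$, and a point $q_i\in Q_i$ of depth greater than $D$. Let $W_i$ be the finite set of $w\in F_i$ with $d(wQ_i,Q_i)\leq R_1+1$.

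Next we choose $T'$ large in terms of all these data, and put
$$M=\{\Delta g\mid\hgt(g(o,o'))\leq T'\}.$$
Finally we choose $\eta\in(0,1)$ small in terms of everything so far. The constants in $O(\cdot)$ below depend only on the data fixed before $T'$.

\textbf{Step 2. The groups.} Define $\rho_i:F_i\to G$ on the basis by $\rho_i(s)=(s,\exp(\eta c_i(s)))$. Then
\begin{equation}\label{E:Linear}
\rho_i(w)=\big(w,\exp(\eta c_i(w)+O(\eta^2))\big)\qquad(w\in W_i).
\end{equation}
Apply Lemma~\ref{L:Bowen} to $\rho_i$ and $M$. We take for $U$ the ball of radius $\eta^2$ in a left invariant Riemannian metric, and for $g_0$ an element of $G_1\times\{1\}$ with $g_0q_i=o$. We get a graph $Y_i$. For a path $\pi=e_1\cdots e_n$ from $v_0$ to $v$ with labels $s_1,\dots,s_n$, put $\delta_\pi=\delta_{e_1}\cdots\delta_{e_n}$. Then
\begin{equation}\label{E:Path}
\delta_\pi P(v)\in P(v_0)\,\rho_i(s_1)U\cdots\rho_i(s_n)U.
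\end{equation}
Let $A_i$ be the group of all $\delta_\pi$ with $\pi$ a loop at $v_0$. Reduced paths have reduced labels, and reduced words in $F_i$ give uniform quasi-geodesics in $\bbH^2$. By \eqref{E:Path} and the local-to-global principle for quasi-geodesics, for small $\eta$ the orbit map of $\pi_1(Y_i,v_0)$ in $\bbH^2$ is a quasi-isometric embedding. So $A_i$ is Schottky.

\textbf{Step 3. States.} Let $\delta_1,\dots,\delta_k$ be given. A \textit{state} consists of a point $x\in\bbH^2$ and, for each $i$, a path $\pi_i$ in $Y_i$ from $v_0$ to a vertex $v_i$. To a state we attach
$$g_i=\delta_i\delta_{\pi_i}P(v_i),\qquad x_i=g_i^{-1}x\in\bbH^2,\qquad z_i=g_i'\exp(\eta f_i(x_i))\,o'\in X'.$$
One should think of $z_i$ as the value of the $i$-th graph over $x$. The state is \textit{admissible} if for all $i$
$$d(x_i,Q_i)<1,\qquad x_i\text{ has depth greater than }D,\qquad\hgt(x,z_i)\leq T.$$
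If $\eta$ and $O$ are small, the state with $x=\delta_1o$ and trivial paths is admissible. Indeed, $x_i$ is then close to $q_i$, and $\delta_i^{-1}(x,z_i)$ is close to $(o,o')$.

The \textit{energy} of a state is $\sum_iu(z_i)$, where $u(z)=(1+d(z,o')^2)^{1/2}$. The function $u$ is smooth on $X'$ with bounded gradient and Hessian, and $|\nabla u(z)|\geq1/\sqrt2$ for $d(z,o')\geq1$.

\textbf{Step 4. The descent.} Suppose that a state is admissible and that $d(z_i,o')\geq1$ for some $i$. We construct an admissible state whose energy is smaller by at least $\eta/2$.

Let $-\lambda_i\in\mathfrak p$ be the gradient of $u\circ g_i'$ at $o'$. Since $d(z_i,g_i'o')=O(\eta)$, we have $|\lambda|\geq1/2$. For each $i$ we mark at most two directions at $x$. One points to a nearest complementary half-plane of $g_i\mathcal C_i$. The other points to $\kappa_1$, if $(x,z_i)$ lies in the horoball $\{\beta_\kappa\geq0\}$. Among at most $2k$ directions there is a gap of at least $4\alpha$. So some sector of angle $\alpha$ makes an angle at least $\alpha$ with all of them. Lemma~\ref{L:Harmonic} gives a point $y$ in this sector with $R_0<d(x,y)<R_1$ such that, with $y_i=g_i^{-1}y$,
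\begin{equation}\label{E:Gain}
\sum_i\langle\lambda_i,f_i(y_i)-f_i(x_i)\rangle>1.
\end{equation}

The depth of $y_i$ is at least $D+1$. For the marked half-plane this follows from (a). All other complementary half-planes have distance more than $D+R_1+1$ from $x_i$.

We also have $\hgt(y,z_i)\leq T-1$. This is clear if $\hgt(x,z_i)\leq T-R_1-1$. Otherwise $\beta_\kappa(x,z_i)>R_1$ for the marked cusp. Then $(y,z_i)$ lies in the same horoball and (b) applies.

Choose $w_i\in W_i$ with $w_i^{-1}y_i\in Q_i$, and prolong $\pi_i$ by the path whose label is the reduced word $w_i$. This path exists. Indeed, by \eqref{E:Path} the elements $g$ that replace $g_i$ along the way keep $g(o,o')$ within distance $O(1)$ of $(x,z_i)$. So $\Delta g\in M$ by the choice of $T'$, and Lemma~\ref{L:Bowen}(ii) provides the next edge.

The new paths and the point $y$ form a state with data $\tilde g_i,\tilde x_i,\tilde z_i$. The element $\tilde g_i$ is within $O(\eta^2)$ of $g_i\rho_i(w_i)$. So $\tilde x_i$ is within $O(\eta^2)$ of $w_i^{-1}y_i$, and
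$$f_i(\tilde x_i)=f_i(y_i)-c_i(w_i)+O(\eta^2).$$
Together with \eqref{E:Linear} this shows that $\tilde z_i$ is within $O(\eta^2)$ of $g_i'\exp(\eta f_i(y_i))\,o'$. In particular $d(\tilde z_i,z_i)=O(\eta)$, and the new state is admissible. By Taylor's formula and \eqref{E:Gain},
$$\sum_i\big(u(\tilde z_i)-u(z_i)\big)=-\eta\sum_i\langle\lambda_i,f_i(y_i)-f_i(x_i)\rangle+O(\eta^2)\leq-\eta/2.$$

\textbf{Step 5. Conclusion.} The energy is positive, so after finitely many steps we reach an admissible state with $d(z_i,o')<1$ for all $i$. All points $g_i(o,o')$ are then within $O(1)$ of $(x,o')$. So the elements $g_1^{-1}g_i$ lie in a fixed compact set. Since $Y_i$ is finite, $g_i=\delta_ia_ie_i$ with $a_i\in A_i$ and $e_i$ in a fixed finite subset of $G$. Put $\delta=\delta_1a_1$. The elements $t_i=\delta^{-1}\delta_ia_i$ of $\Delta$ lie in a fixed compact set, hence in a fixed finite set.
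\end{proof}

\begin{corollary}\label{C:Finite}
Every Schottky subgroup $A_0$ is contained in a Schottky subgroup $A$ for which there is a finite set $\mathcal T\subset\Delta^k$ with the following property. Let $\Gamma_1,\dots,\Gamma_k$ be cofinite subgroups containing $A$, and let $\delta_i\in\Delta$ be such that the groups $\delta_i\Gamma_i\delta_i^{-1}$ are pairwise noncommensurable. Then the $\Delta$-orbit of $(\delta_1\Gamma_1,\dots,\delta_k\Gamma_k)$ contains $(t_1\Gamma_1,\dots,t_k\Gamma_k)$ for some $t\in\mathcal T$.
\end{corollary}
\begin{proof}
By Lemma~\ref{L:Klein}(ii) there are $\tau_i\in\Delta$ such that $A_0$ and the groups $\tau_i^{-1}A_i\tau_i$ generate a Schottky subgroup $A$. Let $\mathcal T$ be the set of tuples $(t_i\tau_i)$ with $t\in\mathcal T_0$.

By Lemma~\ref{L:Ratner} there are $h\in G_1$ and $\gamma_i\in\Gamma_i$ such that all $h\,p_1(\delta_i\gamma_i\tau_i^{-1})$ are as close to $1$ as we wish. So Proposition~\ref{P:Reduction} applies to the elements $\delta_i\gamma_i\tau_i^{-1}$. It gives $\delta_i\gamma_i\tau_i^{-1}A_i=\delta t_iA_i$ with $t\in\mathcal T_0$, and hence $\delta_i\Gamma_i=\delta t_i\tau_i\Gamma_i$.
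\end{proof}

\section{Multiply transitive actions and factorizations}
We now prove Theorems A and B. The set $\mathcal T$ in Corollary~\ref{C:Finite} is known before the cofinite groups are chosen. So we can first identify its elements by adding finitely many generators, and close the funnels afterwards. The first step is the usual extension step in constructions of highly transitive actions, compare \cite{HO,GGS}.

\begin{lemma}\label{L:Merge}
Let $s,t\in\Delta^k$.
\begin{itemize}
\item[(i)] Let $B$ be Schottky. If the cosets $s_iB$ are pairwise distinct and the cosets $t_iB$ are pairwise distinct, then $\langle B,t_1^{-1}bs_1,\dots,t_k^{-1}bs_k\rangle$ is Schottky for some $b\in\Delta$.
\item[(ii)] If $B_1,\dots,B_k$ are Schottky, there is $b\in\Delta$ such that all groups $\langle B_i,t_i^{-1}bs_i\rangle$ are Schottky.
\end{itemize}
\end{lemma}
\begin{proof}
(i) For $i\neq j$ the set $s_iBs_j^{-1}$ does not contain the identity. So $s_i^{-1}\xi$ and $s_j^{-1}\xi$ lie in one $B$-orbit for only countably many $\xi\in\partial\bbH^2$. The same holds for $t$. As $\Omega_B$ is open and dense, we can choose $\xi^-$ and then $\xi^+$ so that the $2k$ points $s_i^{-1}\xi^-$, $t_i^{-1}\xi^+$ lie in distinct $B$-orbits in $\Omega_B$. Let $J^\pm$ be small arcs around $\xi^\pm$ and take $b$ from Lemma~\ref{L:Elements}. Then $t_i^{-1}bs_i$ maps the complement of $s_i^{-1}J^-$ into $t_i^{-1}J^+$, and Lemma~\ref{L:Klein}(i) applies.

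(ii) We argue in the same way. Now we only need that, for each $i$, the points $s_i^{-1}\xi^-$ and $t_i^{-1}\xi^+$ lie in distinct $B_i$-orbits in $\Omega_{B_i}$.
\end{proof}

\begin{theorem}\label{T:Transitive}
Let $\Delta$ be an irreducible lattice in $\PSL(2,\R)^r$ with $r\geq2$, and let $k\geq2$. Every Schottky subgroup of $\Delta$ is contained in a cofinite subgroup $\Gamma$ such that $\Delta$ acts faithfully and $k$-transitively on the infinite set $\Delta/\Gamma$. The lattice $p_1(\Gamma)$ is nonarithmetic, and it is cocompact if $\Delta$ is.
\end{theorem}
\begin{proof}
Take $A$ and $\mathcal T$ from Corollary~\ref{C:Finite}. Start with $B=A$ and run once through the pairs $(s,t)\in\mathcal T^2$. Whenever the hypothesis of Lemma~\ref{L:Merge}(i) holds for the current group $B$, enlarge $B$ as in that lemma. By Proposition~\ref{P:Closing} the final group lies in a cofinite subgroup $\Gamma_0$ with $p_1(\Gamma_0)$ nonarithmetic, and cocompact if $\Delta$ is. Let $\Gamma$ be the commensurator of $\Gamma_0$ in $\Delta$. By the theorem of Margulis, $\Gamma_0$ has finite index in $\Gamma$. So $\Gamma$ is cofinite and is its own commensurator in $\Delta$.

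If the cosets $\delta_1\Gamma,\dots,\delta_k\Gamma$ are distinct, the groups $\delta_i\Gamma\delta_i^{-1}$ are therefore pairwise noncommensurable. By Corollary~\ref{C:Finite}, any two $k$-tuples of distinct cosets can be moved to $(s_i\Gamma)$ and $(t_i\Gamma)$ with $s,t\in\mathcal T$. Cosets that are distinct modulo $\Gamma$ are distinct modulo every subgroup of $\Gamma$. So we did enlarge $B$ at the pair $(s,t)$, and there is $b\in\Delta$ with $t_i^{-1}bs_i\in\Gamma$ for all $i$. This element maps $(s_i\Gamma)$ to $(t_i\Gamma)$.

The kernel of the action projects to a discrete subgroup of $G_1$ that is normalized by the dense subgroup $p_1(\Delta)$. Hence it is trivial.
\end{proof}

\begin{theorem}\label{T:Product}
Let $\Delta$ and $k$ be as above. There are torsion-free cofinite subgroups $\Gamma_1,\dots,\Gamma_k$, with $p_1(\Gamma_i)$ cocompact if $\Delta$ is, such that $\Delta$ acts transitively on $\Delta/\Gamma_1\times\dots\times\Delta/\Gamma_k$. In particular $\Delta=\Gamma_i\Gamma_j$ for $i\neq j$.
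\end{theorem}
\begin{proof}
Take $A$ and $\mathcal T$ from Corollary~\ref{C:Finite}. Start with $B_1=\dots=B_k=A$ and apply Lemma~\ref{L:Merge}(ii) to all pairs in $\mathcal T^2$ in turn. For the final groups $B_i$, all tuples $(t_iB_i)$ with $t\in\mathcal T$ lie in one $\Delta$-orbit.

We choose $\Gamma_i\supset B_i$ inductively by Proposition~\ref{P:Closing}. For $j<i$ the commensurator of $p_1(\Gamma_j)$ in $G_1$ is a lattice, so its translation lengths form a closed discrete set. By density, $p_1(\Delta)$ contains a hyperbolic element whose translation length is in none of these sets. We add a conjugate of it to $B_i$ by Lemma~\ref{L:Klein}(ii) before we apply the proposition. Then no conjugate of $\Gamma_i$ is commensurable with $\Gamma_j$. So Corollary~\ref{C:Finite} applies to every tuple of cosets, and there is only one orbit.
\end{proof}

We return to limit sets. As in \cite{Ge3}, the Furstenberg limit set $F_\Gamma$ is the projection of the regular limit set of $\Gamma$ to $(\partial\bbH^2)^r$.

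\begin{corollary}
The group $\Gamma$ constructed in Theorem~\ref{T:Transitive} is a maximal subgroup of $\Delta$, it is Zariski dense, and $F_\Gamma=(\partial\bbH^2)^r$.
\end{corollary}
\begin{proof}
Maximality follows from $\Delta=\Gamma\cup\Gamma\delta\Gamma$ for all $\delta\notin\Gamma$. Each $p_j(\Gamma)$ is Zariski dense, as it is not virtually solvable. If $\Gamma$ were not Zariski dense, then by Goursat's lemma its projection to some pair of factors would lie in the graph $L$ of an automorphism of $\mathrm{PGL}_2$. An automorphism fixes a subgroup of positive dimension, so every double coset of $L$ has dimension at most $5$. This contradicts the Zariski density of $\Delta$.

The group $\Gamma$ contains an element of Salem type, so $p_j(\Gamma)$ is not discrete for $j\geq2$. By \cite[Theorem A]{Ge3}, $F_\Gamma$ is homeomorphic to $\Lim_{p_1(\Gamma)}\times(\partial\bbH^2)^{r-1}$. This is an $r$-torus, so $F_\Gamma$ is all of $(\partial\bbH^2)^r$ by invariance of domain.
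\end{proof}

\begin{rem}
If $p_1(\Gamma)$ is cocompact, then $d(o',\gamma'o')\leq C\,d(o,\gamma o)+C$ for some $C$ and all $\gamma\in\Gamma$. So the limit set of $\Gamma$ in the geometric boundary of $X$ is a proper subset, even though two double cosets of $\Gamma$ cover $\Delta$.
\end{rem}

\begin{rem}
The action of the finitely presented group $\Delta$ on $\Delta/\Gamma$ is faithful, has finitely generated stabilizers and has two orbits on pairs. By Cornulier's criterion \cite{Co}, the permutational wreath product $W\wr_{\Delta/\Gamma}\Delta$ is finitely presented for every finitely presented group $W$. In the terminology of Zaremsky \cite{Za} the action is of type (A), so the associated twisted Brin--Thompson group is finitely presented and simple.
\end{rem}

Finally we note two limits of the construction. The group $\Gamma$ depends on $k$, and we do not know whether one finitely generated subgroup can serve for all $k$. Also, all our groups have a discrete projection. They do not decide whether a thin subgroup of $\Delta$ can have no discrete projection at all, a question related to those in \cite[Section 3.1]{BFMvL}.

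\begin{thebibliography}{99}

\bibitem{Bo} L.~Bowen, \emph{Free groups in lattices}, Geom. Topol. 13 (2009), 3021--3054.

\bibitem{BFMvL} N.~Brody, D.~Fisher, M.~Mj and W.~van Limbeek, \emph{Greenberg--Shalom's commensurator hypothesis and applications}, arXiv:2308.07785.

\bibitem{BM} M.~Burger and S.~Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES 92 (2000), 151--194.

\bibitem{Co} Y.~de Cornulier, \emph{Finitely presented wreath products and double coset decompositions}, Geom. Dedicata 122 (2006), 89--108.

\bibitem{EP} D.~Epstein and R.~Penner, \emph{Euclidean decompositions of noncompact hyperbolic manifolds}, J. Differential Geom. 27 (1988), 67--80.

\bibitem{Fr} E.~Freitag, \emph{Hilbert modular forms}, Springer, 1990.

\bibitem{GGS} T.~Gelander, Y.~Glasner and G.~Soifer, \emph{Maximal subgroups of countable groups, a survey}, arXiv:1909.09361.

\bibitem{Ge1} S.~Geninska, \emph{The limit set of subgroups of arithmetic groups in $\PSL(2,\mathbb C)^q\times\PSL(2,\R)^r$}, arXiv:1001.1720.

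\bibitem{Ge2} S.~Geninska, \emph{Examples of infinite covolume subgroups of $\PSL(2,\R)^r$ with big limit sets}, arXiv:1103.2555.

\bibitem{Ge3} S.~Geninska, \emph{The limit sets of subgroups of lattices in $\PSL(2,\R)^r$}, arXiv:1501.02583.

\bibitem{HO} M.~Hull and D.~Osin, \emph{Transitivity degrees of countable groups and acylindrical hyperbolicity}, Israel J. Math. 216 (2016), 307--353.

\bibitem{KM1} J.~Kahn and V.~Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012), 1127--1190.

\bibitem{KM2} J.~Kahn and V.~Markovic, \emph{The good pants homology and the Ehrenpreis conjecture}, Ann. of Math. 182 (2015), 1--72.

\bibitem{Ma} G.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MS} G.~Margulis and G.~Soifer, \emph{Maximal subgroups of infinite index in finitely generated linear groups}, J. Algebra 69 (1981), 1--23.

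\bibitem{MY} C.~G.~Moreira and J.-C.~Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001), 45--96.

\bibitem{Ra} M.~Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991), 235--280.

\bibitem{SW} P.~Schmutz Schaller and J.~Wolfart, \emph{Semi-arithmetic Fuchsian groups and modular embeddings}, J. London Math. Soc. 61 (2000), 13--24.

\bibitem{Sc} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978), 555--565.

\bibitem{Ta} K.~Takeuchi, \emph{A characterization of arithmetic Fuchsian groups}, J. Math. Soc. Japan 27 (1975), 600--612.

\bibitem{Za} M.~Zaremsky, \emph{Finite presentability of twisted Brin--Thompson groups}, arXiv:2405.18354.

\end{thebibliography}

\end{document}
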